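\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathrm g}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Four-manifolds below quarter-pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

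\begin{document}

\begin{abstract}
We show that the classification of pointwise quarter-pinched $4$-manifolds persists below $\frac14$: there is $\varepsilon>0$ such that every closed pointwise $(\frac14-\varepsilon)$-pinched $4$-manifold is diffeomorphic to $S^4$, $\R P^4$, or $\C P^2$. Up to homeomorphism, this holds with the explicit constant $\frac17$, which is smaller than the best constant known even for global pinching. We also prove that $\frac15$-pinched homotopy $4$-spheres are diffeomorphic to $S^4$. These results rest on a sharp inequality for curvature operators that comes from the Finsler--Thorpe trick and is suited to the Bochner technique.
\end{abstract}

\maketitle

\section{Introduction}

Sectional curvatures can be compared in two ways. A Riemannian manifold $(M,\g)$ is \emph{globally} $\delta$-pinched if $k\leq\sec\leq k/\delta$ for a constant $k>0$, and \emph{pointwise} $\delta$-pinched if this holds for a positive function $k$. Down to $\delta=\frac14$, the two conditions lead to the same smooth classification, by the work of Brendle and Schoen~\cite{BS1,BS2}, preceded in dimension $4$ by H.~Chen~\cite{Chen}. Below $\frac14$, they are on very unequal footing. For global pinching, results of Berger~\cite{Berger} and Abresch--Meyer~\cite{AM} led to the theorem of Petersen and Tao~\cite{PT} that, for some unspecified $\varepsilon(n)>0$, closed simply-connected $(\frac14-\varepsilon(n))$-pinched $n$-manifolds are diffeomorphic to rank one symmetric spaces. The proofs use injectivity radius estimates, which are lost when $k$ is allowed to vary. As far as we know, the following problem has been open in every dimension $n\geq4$, even up to homeomorphism: \emph{does the classification of pointwise pinched manifolds extend to some $\delta<\frac14$?} The purpose of this paper is to solve it in dimension $4$.

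Our starting point is an idea of Bettiol and Mendes~\cite{BM}. In dimension $4$, the \emph{Finsler--Thorpe trick} converts a bound on $\sec$ into the semidefiniteness of a modified curvature operator $R+t\,*$, and in this form the bound can be fed to the Bochner technique. We modify $R$ twice, once for each bound, and then eliminate both modifications. To state the outcome, write the curvature operator on $\wedge^2\R^4=\wedge^2_+\oplus\wedge^2_-$ as
\begin{equation}\label{eq:blocks}
R=\begin{pmatrix} u\id+W_+ & B^{\mathrm t}\\ B & u\id+W_-\end{pmatrix},\qquad u=\tfrac1{12}\scal,
\end{equation}
where $W=W_+\oplus W_-$ is the Weyl tensor and $B$ represents the traceless Ricci tensor.

\begin{mainthm}\label{thm:A}
If an algebraic curvature operator on $\R^4$ has $k\leq\sec\leq k+L$, then
\begin{align}
|W|^2+4|B|^2&\leq 8L(u-k),\label{eq:A1}\\
\big(|W_+|+|W_-|\big)^2+\tfrac83|B|^2&\leq 8L(u-k).\label{eq:A2}
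\end{align}
\end{mainthm}

Both inequalities are equalities for $\C P^2$ and for $S^2\times\R^2$, see Example~\ref{ex:sharp}. Two-sided modifications of $R$ were used before by Bettiol, Kummer, and Mendes~\cite{BKM}, to bound the Euler characteristic and signature of pinched $4$-manifolds. The advantage of \eqref{eq:A1} is that its left-hand side is exactly what appears in the conformally invariant Bochner inequality of Gursky~\cite{Gursky98}, which does not notice whether $k$ is constant. This gives our first geometric result.

\begin{mainthm}\label{thm:B}
A closed pointwise $\frac17$-pinched $4$-manifold is homeomorphic to $S^4$, $\R P^4$, or $\C P^2$.
\end{mainthm}

Under \emph{global} pinching, this classification was obtained by Ville~\cite{Ville} for $\delta\geq\frac4{19}$ and by Seaman~\cite{Seaman} for $\delta\geq0.188$. The best constant we are aware of is $\frac{1}{1+3\sqrt3}\approx0.161$, due to Bettiol, Kummer, and Mendes~\cite{BKM}, building on Di\'ogenes and Ribeiro~\cite{DR}. These arguments depend on a lower bound for the first eigenvalue of the Laplacian. Theorem~\ref{thm:B} lowers the constant to $\frac17\approx0.143$ and, at the same time, removes the global hypothesis.

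Next comes the smooth classification, which completes the solution of the above problem in dimension $4$.

\begin{mainthm}\label{thm:C}
There exists $\varepsilon>0$ such that every closed pointwise $(\frac14-\varepsilon)$-pinched $4$-manifold is diffeomorphic to $S^4$, $\R P^4$, or $\C P^2$.
\end{mainthm}

If $b_2>0$, we deduce this from Theorem~\ref{thm:A} and a gap theorem of Chang, Gursky, and Zhang~\cite{CGZ}. If $b_2=0$, the sphere theorem of Chang, Gursky, and Yang~\cite{CGY} leaves one scenario open, in which the curvature looks like that of $\C P^2$ on half of the manifold and like that of $\overline{\C P^2}$ on the other half. We rule it out using the second Bianchi identity. In the simply-connected case, one could instead invoke the $L^2$ Einstein gap announced in the recent preprint~\cite{OA}; our proof is independent of it.

As in \cite{PT}, the number $\varepsilon$ is not explicit. For global pinching and $b_2=0$, we are able to give what appears to be the first differentiable sphere theorem with an explicit constant below $\frac14$ in a dimension $n\geq4$.

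\begin{mainthm}\label{thm:D}
A closed $4$-manifold with $1\leq\sec\leq5$ is either diffeomorphic to $S^4$ or $\R P^4$, or else homeomorphic to $\C P^2$.
\end{mainthm}

Theorems~\ref{thm:B} and \ref{thm:D} immediately yield the following obstructions.

\begin{maincor}
None of $S^2\times S^2$, $\C P^2\#\C P^2$, and $\C P^2\#\overline{\C P^2}$ admits a pointwise $\frac17$-pinched metric. No exotic $S^4$ or exotic $\R P^4$ admits a globally $\frac15$-pinched metric.
\end{maincor}

We do not claim that $\frac17$ or $\frac15$ is optimal, and we do not determine the smooth structure in the last case of Theorem~\ref{thm:D}. The problem for $n\geq5$ is also left open. For recent Bochner-type results in all dimensions, under pointwise comparison of sectional and scalar curvature, see \cite{Ge,LMP}.

Section~\ref{sec:prelim} collects the tools and the classification results that we quote. The algebraic Theorem~\ref{thm:A} is established in Section~\ref{sec:algebra}. Sections~\ref{sec:top}, \ref{sec:smooth}, and \ref{sec:sphere} are devoted to Theorems~\ref{thm:B}, \ref{thm:C}, and \ref{thm:D}, in this order.

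\subsection*{Conventions}
Manifolds are connected. The bivectors $e_i\wedge e_j$, $i<j$, are orthonormal, and $\sec(\sigma)=\langle R\sigma,\sigma\rangle$ for unit decomposable $\sigma$. The blocks in \eqref{eq:blocks} carry the Hilbert--Schmidt norm, so $4|B|^2=|\Ric-\frac14\scal\,\g|^2$. We denote by $w$ the largest eigenvalue of $W$, which satisfies $w^2\leq\frac23|W|^2$, and we set
\[
Q=6u^2-2|B|^2.
\]
The functions $u$, $w$, $Q$, $|W|$, and $|B|$ do not depend on an orientation. A bar over a function denotes its mean value, and $\|\cdot\|_p$ is the $L^p$-norm.

\section{Bochner technique and conformal invariants}\label{sec:prelim}

This section contains no new results. It fixes the precise form in which known ones are used later.

\subsection{The Finsler--Thorpe trick}
The Hodge star $*$ equals $\pm\id$ on $\wedge^2_\pm$, and $\langle *\sigma,\sigma\rangle=0$ if and only if $\sigma$ is decomposable. Thus, adding a multiple of $*$ to $R$ has no effect on $\sec$. We need the following, see \cite{Thorpe} and \cite[\S6]{BM}.

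\begin{proposition}\label{prop:thorpe}
An algebraic curvature operator $R$ on $\R^4$ has $\sec\geq0$ if and only if $R+t\,*$ is positive-semidefinite for some $t\in\R$.
\end{proposition}

\subsection{Harmonic $2$-forms}
Let $(M^4,\g)$ be closed and oriented. On $\wedge^2_\pm TM$, the Hodge Laplacian is $\nabla^*\nabla+4u-2W_\pm$. Hence, by the Bochner technique,
\begin{equation}\label{eq:bochner}
w<2u \ \text{ on } M\quad\Longrightarrow\quad b_2(M)=0.
\end{equation}
The Euler characteristic and the signature are given by
\begin{equation}\label{eq:GB}
8\pi^2\chi=\int_M \big(Q+|W|^2\big),\qquad 12\pi^2\tau=\int_M\big(|W_+|^2-|W_-|^2\big).
\end{equation}
In particular, $\int_MQ$ is conformally invariant. If $\scal>0$, then the Yamabe constant $Y$ of $\g$ is positive, and
\begin{equation}\label{eq:yamabe}
Y\|\phi\|_4^2\leq\int_M \big(6|\nabla\phi|^2+12u\phi^2\big) \ \text{ for all }\phi,\qquad Y^2\geq24\int_MQ.
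\end{equation}
The second inequality follows by computing $\int_MQ$ in a Yamabe metric. Combining \eqref{eq:yamabe} with the Weitzenb\"ock formula and the refined Kato inequality gives an integral version of \eqref{eq:bochner}.

\begin{proposition}[Gursky~\cite{Gursky98}]\label{prop:gursky}
If $\scal>0$ and $b_+(M)>0$, then $\int_M|W_+|^2\geq\int_MQ$. Likewise, if $\scal>0$ and $b_-(M)>0$, then $\int_M|W_-|^2\geq\int_MQ$.
\end{proposition}

By \eqref{eq:GB}, this is equivalent to the usual statement $\int_M|W_\pm|^2\geq\frac{4\pi^2}{3}(2\chi\pm3\tau)$.

\subsection{Recognizing smooth structures}
In our notation, the three theorems we rely on read as follows.

\begin{theorem}\label{thm:known}
There is $\varepsilon_0>0$ such that the following hold for every closed Riemannian $4$-manifold with $\scal>0$.
\begin{enumerate}[\rm (i)]
\item {\rm(Chang--Gursky--Yang~\cite{CGY})} If $\int_M|W|^2<\int_MQ$, then $M$ is diffeomorphic to $S^4$ or $\R P^4$.
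\item {\rm(Chang--Gursky--Zhang~\cite{CGZ})} If $M$ is oriented, $b_+(M)>0$, and $\int_M|W|^2<(1+\varepsilon_0)\int_MQ$, then $M$ is diffeomorphic to $\C P^2$.
\item {\rm(Hamilton~\cite{Hamilton}, Chen--Zhu~\cite{CZ06})} If $\pi_1(M)$ has order at most $2$ and $w<2u$ everywhere, then $M$ is diffeomorphic to $S^4$ or $\R P^4$.
\end{enumerate}
\end{theorem}

The condition $w<2u$ in (iii) is positive isotropic curvature. Recall also that, by Synge's Theorem, a closed $4$-manifold with $\sec>0$ is simply-connected if it is orientable, and has fundamental group $\mathbb Z_2$ otherwise.

\section{Algebraic consequences of pinching}\label{sec:algebra}

We now prove Theorem~\ref{thm:A} and rewrite it in a form that does not involve $k$. The two bounds on $\sec$ trap a modification of $R-k\id$ between $0$ and a block-scalar operator, and taking a trace does the rest.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
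By Proposition~\ref{prop:thorpe}, there are $t,t'\in\R$ such that
\begin{equation}\label{eq:twomods}
X:=R-k\id+t\,*\geq0,\qquad (k+L)\id-R+t'*\geq0.
\end{equation}
Thus $0\leq X\leq D$, where $D=L\id+\theta\,*$ and $\theta=t+t'$. Replacing $L$ with a slightly larger number and passing to the limit at the end, we may assume that $|\theta|<L$. The diagonal blocks of $X$ are $A_\pm=(u-k\pm t)\id+W_\pm$, and its off-diagonal blocks are $B$ and $B^{\mathrm t}$. Set $\alpha_\pm=|A_\pm|$.

From $0\leq X\leq D$, we get $X^{1/2}D^{-1}X^{1/2}\leq\id$, and hence $XD^{-1}X\leq X$. Taking traces,
\[
\frac{\alpha_+^2+|B|^2}{L+\theta}+\frac{\alpha_-^2+|B|^2}{L-\theta}\leq\tr X=6(u-k).
\]
The triangle inequality in $\R^2$ and the Cauchy--Schwarz inequality now eliminate $\theta$:
\begin{equation}\label{eq:key}
(\alpha_++\alpha_-)^2+4|B|^2\leq\Big(\sqrt{\alpha_+^2+|B|^2}+\sqrt{\alpha_-^2+|B|^2}\Big)^2\leq12L(u-k).
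\end{equation}
Since $A_\pm\geq0$, we have $\tr A_\pm\geq\alpha_\pm$, and so
\begin{equation}\label{eq:Walpha}
|W_\pm|^2=\alpha_\pm^2-\tfrac13(\tr A_\pm)^2\leq\tfrac23\alpha_\pm^2.
\end{equation}
Multiplying \eqref{eq:key} by $\frac23$ proves \eqref{eq:A2}.

Given $\lambda>0$, let $S$ be the operator equal to $\lambda\id$ on $\wedge^2_+$ and to $-\lambda^{-1}\id$ on $\wedge^2_-$. Both $X$ and $SXS$ are positive-semidefinite, so
$0\leq\tr(XSXS)=\lambda^2\alpha_+^2+\lambda^{-2}\alpha_-^2-2|B|^2$.
Optimizing in $\lambda$ gives
\begin{equation}\label{eq:Balpha}
|B|^2\leq\alpha_+\alpha_-.
\end{equation}
By \eqref{eq:Walpha} and \eqref{eq:Balpha},
\[
|W|^2+4|B|^2\leq\tfrac23(\alpha_+^2+\alpha_-^2)+\tfrac43\alpha_+\alpha_-+\tfrac83|B|^2=\tfrac23\big((\alpha_++\alpha_-)^2+4|B|^2\big),
\]
and \eqref{eq:A1} follows from \eqref{eq:key}.
\end{proof}

\begin{example}\label{ex:sharp}
The Fubini--Study metric has $k=1$, $L=3$, $u=2$, $|W_+|^2=24$, and $W_-=B=0$. The operator $k\id+L\,\sigma\otimes\sigma$, where $\sigma=e_1\wedge e_2$, has $u-k=L/6$, $|W_\pm|^2=L^2/6$, and $|B|^2=L^2/4$. In both cases, \eqref{eq:A1} and \eqref{eq:A2} are equalities.
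\end{example}

\begin{corollary}\label{cor:pinched}
Suppose $0<k\leq\sec\leq(1+\ell)k$. Then
\begin{equation}\label{eq:pinched}
|W|^2+4|B|^2\leq2\ell u^2,\qquad |W|^2+2|W_+||W_-|+\tfrac83|B|^2\leq2\ell u^2.
\end{equation}
If $\ell\leq6$, then
\begin{equation}\label{eq:WQ}
Q\geq(6-\ell)u^2,\qquad |W|^2\leq\tfrac{\ell}{3}\,Q.
\end{equation}
Moreover, if $\ell=6$ and $|W|^2=2Q$, then $w<2u$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:A} with $L=\ell k$ and use $4k(u-k)\leq u^2$ to obtain \eqref{eq:pinched}. The first inequality in \eqref{eq:pinched} implies both statements in \eqref{eq:WQ}.

Suppose $\ell=6$ and $|W|^2=2Q$, that is, $|W|^2+4|B|^2=12u^2$. Then $u=2k$, and equality holds in \eqref{eq:key}, \eqref{eq:Walpha}, and \eqref{eq:Balpha}. Therefore $\alpha_\pm=\tr A_\pm$, so that $\alpha_++\alpha_-=6k$, and $36k^2+4\alpha_+\alpha_-=72k^2$. This forces $\alpha_\pm=3k$, whence $w\leq\frac23\max\alpha_\pm=2k<2u$.
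\end{proof}

We also record two classical bounds, which can be read off from \eqref{eq:twomods}.

\begin{lemma}\label{lem:w}
If $k\leq\sec\leq k+L$, then $w\leq4(u-k)$ and $w\leq2(k+L-u)$.
\end{lemma}

\begin{proof}
The diagonal blocks in \eqref{eq:twomods} have nonnegative trace, so $|t|\leq u-k$ and $|t'|\leq k+L-u$. It follows that $-2(u-k)\id\leq W_\pm\leq2(k+L-u)\id$. The lower bound gives $w\leq4(u-k)$, because $W_\pm$ is a traceless $3\times3$ matrix.
\end{proof}

\section{Topological classification}\label{sec:top}

With Corollary~\ref{cor:pinched} in hand, Theorem~\ref{thm:B} has a short proof. The passage from $\int|W|^2<2\int Q$ to the topology of the manifold is due to Chang, Gursky, and Zhang~\cite{CGZ}. We repeat it in order to include the case of equality.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $N$ be the universal cover of $M$, which is closed. By Corollary~\ref{cor:pinched} with $\ell=6$, we have $|W|^2\leq2Q$ at all points.

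Suppose that $b_+(N)>0$ and $b_-(N)>0$. Adding the two inequalities in Proposition~\ref{prop:gursky} gives $\int_N|W|^2\geq2\int_NQ$, so $|W|^2\equiv2Q$. By Corollary~\ref{cor:pinched}, we then have $w<2u$ everywhere, which contradicts \eqref{eq:bochner}.

We may thus orient $N$ so that $\tau=b_2(N)=:b$, and $\chi=2+b$. By \eqref{eq:GB},
\[
12\pi^2b\leq\int_N|W|^2\leq\frac23\int_N\big(Q+|W|^2\big)=\frac{16\pi^2}{3}(2+b).
\]
Hence $b\leq\frac85$, that is, $b=0$ or $b=1$. As $N$ is smooth, Freedman's classification~\cite{Freedman} shows that it is homeomorphic to $S^4$ or $\C P^2$.

If $M\neq N$, then $\chi(N)=2\chi(M)$ is even. So $N$ is homeomorphic to $S^4$, and $M$ is homotopy equivalent to $\R P^4$. A smooth manifold of this homotopy type is homeomorphic to $\R P^4$, see \cite{HKT}.
\end{proof}

\begin{remark}
The constant $\frac17$ is the smallest one for which $|W|^2\leq2Q$ holds. Indeed, by Example~\ref{ex:sharp}, the operator $\id+\ell\,\sigma\otimes\sigma$ violates this inequality for every $\ell>6$.
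\end{remark}

\section{Smooth classification}\label{sec:smooth}

The goal here is Theorem~\ref{thm:C}. Besides the results of Section~\ref{sec:prelim}, we use three standard facts about closed $4$-manifolds with $\Ric\geq0$.
\begin{enumerate}[\rm (a)]
\item There is a universal $C$ such that $\|u-\bar u\|_2\leq C\|B\|_2$. This is the almost-Schur lemma of De Lellis and Topping~\cite{DT}.
\item A Sobolev inequality $\|\phi\|_4\leq C(\|\nabla\phi\|_2+\|\phi\|_2)$ bounds the volume of unit balls from below in terms of $C$, see \cite[Lemma~2.2]{Hebey}. Together with an upper bound on the total volume, it therefore bounds the diameter.
\item Lipschitz functions satisfy $\min_{m\in\R}\|\psi-m\|_1\leq C\|\nabla\psi\|_1$, where $C$ depends only on an upper bound for the diameter, see \cite{Buser}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose the statement is false. Then there are closed $4$-manifolds $(M_i,\g_i)$, none of them diffeomorphic to $S^4$, $\R P^4$, or $\C P^2$, that are pointwise $\frac{1}{1+\ell_i}$-pinched, with $\ell_i\searrow3$. For large $i$, it follows from \eqref{eq:WQ} and Theorem~\ref{thm:known}\,(ii) that $M_i$ is not homeomorphic to $\C P^2$. By Theorem~\ref{thm:B}, its universal cover $N_i$ is then homeomorphic to $S^4$.

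From now on, we work on $N=N_i$ and drop the index. Limits are taken as $i\to\infty$, and $C$ denotes constants that do not depend on $i$. Rescale the metric so that $\bar u=1$. By Theorem~\ref{thm:known}\,(i), applied to $M_i$, and by \eqref{eq:GB},
\begin{equation}\label{eq:bad}
\int_N|W|^2\geq\int_NQ,\qquad \int_N\big(Q+|W|^2\big)=16\pi^2,\qquad \int_N|W_+|^2=\int_N|W_-|^2.
\end{equation}

\smallskip
\emph{Step 1. The function $3u^2+|W_+|^2$ is almost two-valued.}
By \eqref{eq:WQ} and \eqref{eq:bad}, we have $\int_Nu^2\leq C$. Let $\Theta=2\ell u^2-|W|^2$, so that $\Theta\geq2|W_+||W_-|+\frac83|B|^2$ by \eqref{eq:pinched}. The first part of \eqref{eq:bad} gives
\[
\int_N\Theta\leq2(\ell-3)\int_Nu^2+2\int_N|B|^2\leq2(\ell-3)\int_Nu^2+\frac34\int_N\Theta.
\]
Therefore $\int_N\Theta\to0$. In particular, $\|B\|_2\to0$ and $\int_N|W_+||W_-|\to0$. By (a), we also have $\|u-1\|_2\to0$, and hence $\big\||W|^2-6\big\|_1\to0$. It now follows from \eqref{eq:bad} that $\vol(N)\to\frac{4\pi^2}3$ and $\int_NQ\to8\pi^2$.

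Let $U=\{|W_+|\geq|W_-|\}$ and $U'=N\setminus U$, with characteristic functions $1_U$ and $1_{U'}$. Since $\min\{|W_+|^2,|W_-|^2\}\leq|W_+||W_-|$, the functions $|W_+|^2-6\cdot1_U$ and $|W_-|^2-6\cdot1_{U'}$ tend to $0$ in $L^1$. Using the last part of \eqref{eq:bad}, we obtain
\begin{equation}\label{eq:twovalued}
\vol(U),\,\vol(U')\to\tfrac{2\pi^2}{3},\qquad \big\|3u^2+|W_+|^2-9\cdot1_U-3\cdot1_{U'}\big\|_1\to0.
\end{equation}

\smallskip
\emph{Step 2. Uniform analytic estimates.}
By \eqref{eq:yamabe}, the Yamabe constants are bounded away from $0$. By H\"older's inequality,
\begin{equation}\label{eq:potential}
\int_Nu\phi^2\leq\|\phi\|_2^2+\|u-1\|_2\,\|\phi\|_4^2.
\end{equation}
For large $i$, the last term can be absorbed in \eqref{eq:yamabe}, and we get
\begin{equation}\label{eq:sobolev}
\|\phi\|_4\leq C\big(\|\nabla\phi\|_2+\|\phi\|_2\big).
\end{equation}
By (b), the diameters are bounded, so (c) holds with a uniform constant.

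Let $E=\wedge^2_+TN$, with its Levi-Civita connection. Denote by $\dd$ the exterior covariant derivative on $E$-valued forms, and by $\dd^\pm$ its self-dual and anti-self-dual parts on $1$-forms. The operator
\[
\mathcal D=(\dd^*,\sqrt2\,\dd^+)\colon\Omega^1(E)\longrightarrow\Omega^0(E)\oplus\Omega^2_+(E)
\]
is a twisted Dirac operator. Thus, $\mathcal D^*\mathcal D$ and $\mathcal D\mathcal D^*$ differ from $\nabla^*\nabla$ by endomorphisms that depend linearly on $R$. We have $|R|\leq Cu$, by \eqref{eq:pinched}. Applying \eqref{eq:potential} and \eqref{eq:sobolev} to the norm of a section, together with Kato's inequality, we find that for large $i$ and all sections $\eta$ and $\Psi$,
\begin{equation}\label{eq:garding}
\|\nabla\eta\|_2\leq C\big(\|\mathcal D\eta\|_2+\|\eta\|_2\big),\qquad \|\nabla\Psi\|_2\leq C\big(\|\mathcal D^*\Psi\|_2+\|\Psi\|_2\big).
\end{equation}

\smallskip
\emph{Step 3. The block $u\id+W_+$ is close to a section with bounded energy.}
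Composing $R$ with the projection onto $E$ gives an $E$-valued $2$-form $F$. Its self-dual part is $F^+=u\id+W_+$, and its anti-self-dual part satisfies $|F^-|=|B|$. The second Bianchi identity states that $\dd F=0$. By Stokes' Theorem, the $L^2$-products therefore satisfy
\begin{equation}\label{eq:bianchi}
\langle F^+,\dd^+\eta\rangle=\langle F^-,\dd^-\eta\rangle\quad\text{for all }\eta\in\Omega^1(E).
\end{equation}
Let $\Phi=(0,F^+)$, let $\Psi$ be the smooth solution of $\Psi+\mathcal D\mathcal D^*\Psi=\Phi$, and set $\eta=\mathcal D^*\Psi$. Pairing the equation with $\Psi$ shows that $\|\Psi\|_2$ and $\|\mathcal D^*\Psi\|_2$ are at most $\|\Phi\|_2\leq C$. So $\|\nabla\Psi\|_2\leq C$, by \eqref{eq:garding}. Pairing it with $\mathcal D\eta$ instead, and using \eqref{eq:bianchi} and \eqref{eq:garding},
\[
\|\eta\|_2^2+\|\mathcal D\eta\|_2^2=\langle\Phi,\mathcal D\eta\rangle=\sqrt2\,\langle F^-,\dd^-\eta\rangle\leq C\|B\|_2\big(\|\mathcal D\eta\|_2+\|\eta\|_2\big).
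\]
Consequently, $\|\Phi-\Psi\|_2=\|\mathcal D\eta\|_2\leq C\|B\|_2\to0$.

\smallskip
\emph{Step 4. Conclusion.}
Note that $|\Phi|^2=3u^2+|W_+|^2$ and $\sqrt3<2<\frac52<3$. By \eqref{eq:twovalued} and Step 3, each of the sets $\{|\Psi|\leq2\}$ and $\{|\Psi|\geq\frac52\}$ has volume tending to $\frac{2\pi^2}3$, while $Z=\{2<|\Psi|<\frac52\}$ has volume tending to $0$. Consider the Lipschitz function $\psi=\min\big\{\max\{|\Psi|,2\},\frac52\big\}$. On the one hand, $\min_m\|\psi-m\|_1$ is bounded away from $0$. On the other hand,
\[
\|\nabla\psi\|_1\leq\vol(Z)^{1/2}\,\|\nabla\Psi\|_2\to0.
\]
This contradicts (c).
\end{proof}

\section{A differentiable sphere theorem}\label{sec:sphere}

It remains to prove Theorem~\ref{thm:D}. If a homotopy sphere with $1\leq\sec\leq5$ is not conformal to a metric with positive isotropic curvature, then $w$ must be large on a substantial part of it. The Chern--Gauss--Bonnet formula then forces the volume to be smaller than Klingenberg's injectivity radius estimate allows.

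\subsection{A lower bound for the volume}
Let $\rho=\pi/\sqrt5$ and $s(r)=\sin(\sqrt5\,r)/\sqrt5$. For $0\leq j\leq3$, define
\[
I(j)=\int_0^\rho(\sin r)^{3-j}\,s(r)^j\,\dd r,\qquad H(j)=\frac{8}{I(j)}.
\]
The next lemma refines G\"unther's inequality by taking the mean scalar curvature into account. The idea of averaging over the geodesic flow goes back to Berger and Green~\cite{Green}.

\begin{lemma}\label{lem:volume}
If $N^4$ is closed and simply-connected, with $1\leq\sec\leq5$, then $\vol(N)\geq16\pi^2/H(j)$, where $j=\frac34(\bar u-1)$.
\end{lemma}

\begin{proof}
Fix $0<r<\rho$ and a unit vector $v$. In a parallel frame along the geodesic $\gamma_v$, the Jacobi operator on $\dot\gamma_v^\perp$ is $\id+4P(t)$, with $0\leq P(t)\leq\id$. For $0\leq\lambda\leq1$, let $Y_\lambda$ be the matrix solution of
\[
Y''+(\id+4\lambda P)Y=0,\qquad Y(0)=0,\quad Y'(0)=\id.
\]
Then $J(v,r)=\det Y_1(r)$ is the volume density in polar coordinates, and $\det Y_0(r)=\sin^3r$. Since $r<\rho$, the operator $-\frac{\dd^2}{\dd t^2}-\id-4\lambda P$ on $[0,r]$, with Dirichlet conditions, is positive. Let $G_\lambda(t,t')$ be its Green's function. By variation of parameters,
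\[
\frac{\dd}{\dd\lambda}\log\det Y_\lambda(r)=-4\int_0^r\tr\big(G_\lambda(t,t)P(t)\big)\,\dd t.
\]
Moreover, for every vector $\xi$,
\[
\langle G_\lambda(t,t)\xi,\xi\rangle=\max_{\zeta\in W^{1,2}_0}\left(2\langle\xi,\zeta(t)\rangle-\int_0^r\big(|\zeta'|^2-\langle(\id+4\lambda P)\zeta,\zeta\rangle\big)\right)
\]
is nondecreasing in $P$. Hence $G_\lambda(t,t)\leq g_\lambda(t)\id$, where $g_\lambda(t)\id$ is its value for $P\equiv\id$. Setting $m(t)=4\int_0^1g_\lambda(t)\,\dd\lambda$ and integrating in $\lambda$, we get
\begin{equation}\label{eq:logJ}
\log J(v,r)\geq3\log\sin r-\int_0^rm(t)\tr P(t)\,\dd t.
\end{equation}
Equality holds if $P\equiv\id$, which shows that $\int_0^rm=\log\big(\sin r/s(r)\big)$.

Now average \eqref{eq:logJ} over the unit tangent bundle. The geodesic flow preserves the Liouville measure, so $\tr P(t)=\frac14\big(\!\Ric(\dot\gamma_v(t),\dot\gamma_v(t))-3\big)$ has mean value $j$, for every $t$. By Jensen's inequality, the mean value of $J(\cdot,r)$ is at least $(\sin r)^{3-j}s(r)^j$. Finally, the injectivity radius of $N$ is at least $\rho$, by Klingenberg~\cite{Klingenberg}. Thus, balls of radius $\rho$ have mean volume at least $2\pi^2I(j)$, and $\vol(N)$ is no smaller.
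\end{proof}

\subsection{Two elementary estimates}

\begin{lemma}\label{lem:H}
If $\frac58\leq j\leq2$, then $H(j)<11+\frac{128}{3}j$.
\end{lemma}

\begin{proof}
Let $c=\cos\rho=0.16507\ldots$. Direct integration gives
\[
I(0)=\tfrac23-c+\tfrac13c^3,\quad I(1)=\tfrac15-c^2,\quad I(2)=\tfrac2{19}(1-c),\quad I(3)=\tfrac4{75}.
\]
Hence $H(0)>15.9$, $H(1)<46.4$, $91<H(2)<91.1$, and $H(3)=150$. By H\"older's inequality, $\log H$ is concave, so it lies below each of its secant lines outside the corresponding interval. The secants over $[1,2]$, $[0,1]$, and $[2,3]$ give the following upper bounds for $H$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
Range of $j$ & Bound for $H(j)$ & Bound at endpoints & $11+\frac{128}3j$ at endpoints\\
\hline
$[\frac58,1]$ & $46.4\cdot0.51^{1-j}$ & $\leq36.1,\ \leq46.4$ & $>37.6,\ >53.6$\\
$[1,\frac54]$ & $46.4\cdot3^{j-1}$ & $\leq46.4,\ \leq61.1$ & $>53.6,\ >64.3$\\
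$[\frac54,2]$ & $91.1\cdot0.61^{2-j}$ & $\leq62.9,\ \leq91.1$ & $>64.3,\ >96.3$\\
\hline
\end{tabular}
\end{center}
Each bound is a convex function of $j$, so the comparison at the endpoints suffices.
\end{proof}

\begin{lemma}\label{lem:pointwise}
Let $R$ be an algebraic curvature operator on $\R^4$ with $1\leq\sec\leq5$. Set $e=u-1$ and $x=4+2u-w$. Then $x\geq\frac{10}3$, and
\begin{gather}
\frac4x\leq\frac23+\frac25\,e,\qquad \frac4x\leq\frac65-\frac{12}{35}\Big(e-\frac43\Big),\label{eq:chords}\\
Q+|W|^2\geq11+32e+100\Big(\frac4x-1\Big).\label{eq:certificate}
\end{gather}
\end{lemma}

\begin{proof}
We have $0\leq e\leq4$ and $x=6+2e-w$. By Lemma~\ref{lem:w},
\[
x\geq\max\{6-2e,\,4e-2\}\geq\tfrac{10}3.
\]
The right-hand sides in \eqref{eq:chords} are the chords of the convex functions $4/(6-2e)$ over $[0,\frac43]$ and $4/(4e-2)$ over $[\frac43,4]$. Outside these intervals, they exceed $\frac65\geq\frac4x$. This proves \eqref{eq:chords}.

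By \eqref{eq:A1}, we have $2|B|^2\leq16e-\frac12|W|^2$, and so
\[
Q+|W|^2\geq6(1+e)^2-16e+\tfrac32|W|^2\geq6(1+e)^2-16e+\tfrac94w^2.
\]
Set $y=6-x$, so that $w=y+2e$ and $e\geq y/2$. For \eqref{eq:certificate}, it is then enough to show that $xT\geq400$, where
\[
T=6e^2-36e+\tfrac94w^2+95=15e^2+(9y-36)e+\tfrac94y^2+95.
\]
If $x\geq4.5$, minimizing over all $e\in\R$ gives $T\geq0.9\,(12-x)^2+41$. Therefore
\[
xT-400\geq(x-4.5)\big(0.9x^2-17.55x+91.625\big)+12.3125>0,
\]
as the quadratic factor has negative discriminant. If $\frac{10}3\leq x\leq4.5$, then $y\geq\frac32$ and $T$ is increasing in $e$ for $e\geq y/2$. So $T\geq10.5y^2-18y+95$. Writing $h=x-4\geq-\frac23$, we obtain
\[
xT-400\geq10.5h^3+18h^2+5h+4\geq11h^2+5h+4>0.\qedhere
\]
\end{proof}

\subsection{Conformal change to positive isotropic curvature}
The use of Lichnerowicz's eigenvalue estimate below is in the spirit of \cite{Ville,Seaman,DR}, and the conformal change is that of Chen and Zhu~\cite{CZ14}.

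\begin{proof}[Proof of Theorem~\ref{thm:D}]
By Theorem~\ref{thm:B}, we may assume that the universal cover $N$ of $M$ is homeomorphic to $S^4$. Let $e$ and $x$ be the functions on $N$ defined in Lemma~\ref{lem:pointwise}. We claim that $\overline{4/x}<1$.

If not, averaging \eqref{eq:chords} gives $\frac56\leq\bar e\leq\frac{23}{12}$, so $j=\frac34\bar e$ lies in $[\frac58,2]$. Averaging \eqref{eq:certificate}, and using \eqref{eq:GB} and Lemma~\ref{lem:volume}, we find
\[
11+\tfrac{128}{3}j=11+32\bar e\leq\overline{Q+|W|^2}=\frac{16\pi^2}{\vol(N)}\leq H(j).
\]
This contradicts Lemma~\ref{lem:H} and proves the claim.

Let $V=2u-w=x-4$. Since $\Ric\geq3$, the first nonzero eigenvalue of the Laplacian on $N$ is at least $4$. Together with the Cauchy--Schwarz inequality, this gives, for every function $\phi$,
\[
\overline{|\nabla\phi|^2+V\phi^2}\ \geq\ \overline{x\phi^2}-4\,(\bar\phi)^2\ \geq\ \overline{x\phi^2}\,\big(1-\overline{4/x}\,\big).
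\]
Thus, the operator $\nabla^*\nabla+V$ has positive first eigenvalue on $N$, and hence also on $M$. As $V$ is continuous, there is a smooth function $V_0\leq V$ on $M$ such that $\nabla^*\nabla+V_0$ still has positive first eigenvalue. Let $\phi>0$ be a corresponding eigenfunction. By the conformal transformation laws for $\scal$ and $W$, the value of $2u-w$ for the metric $\phi^2\g$ is
\[
\phi^{-3}\big(\nabla^*\nabla\phi+V\phi\big)>0.
\]
By Theorem~\ref{thm:known}\,(iii), $M$ is diffeomorphic to $S^4$ or $\R P^4$.
\end{proof}

\end{document}
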